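\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper]{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbb{E}}
\newcommand{\B}{\{0,1\}}
\newcommand{\err}{\mathrm{err}}
\newcommand{\topic}[1]{\vspace{.2in}\noindent{\bf #1}}

\begin{document}
\title{Deterministic Randomness Extraction from Santha-Vazirani and General Weak Sources with Few Untrusted Devices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
No deterministic function extracts an almost unbiased bit from every Santha-Vazirani (SV) source. Beigi, Etesami and Gohari showed that this remains true over larger alphabets unless the adversary's dice obey a linear relation. A deterministic extractor can do more if it may question untrusted devices that cannot communicate with one another. We study how many devices it needs.

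Two devices suffice for every generalized SV source that has no deterministic die. This holds even if the source is made public and the devices and the adversary are limited only by no-signaling. For arbitrary $n$-bit sources of min-entropy $k\ge C\log n$, we show that $O(n/k)$ devices suffice for any fixed error. Against quantum adversaries, $O(n/k)$ devices give $\Omega(k)$ bits with error $2^{-\Omega(k)}$. These results assume that the devices' prior information about the source is classical.

We then prove that $\Omega(n/k)$ devices are necessary for extractors that, like ours, choose their questions from the source alone. Every extractor that questions each device at most $T\ge2$ times needs $\Omega(n/(k\log T))$ devices, and every extractor needs about $\log(n/k)$. Thus a bounded number of devices suffices if and only if the entropy rate is bounded away from zero.
\end{abstract}

\section{Introduction}

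A randomized algorithm can cope with a weak source of randomness by running a seeded extractor on all seeds and taking a vote. Cryptography and other one-shot tasks need a single good sample, so one would like to extract it without any seed.

Santha and Vazirani~\cite{SV} proved that this is impossible even for a very mild kind of weakness. In their model, an adversary produces each bit by tossing one of two biased coins, chosen after seeing the earlier bits. Beigi, Etesami and Gohari~\cite{BEG} replaced the coins by dice. When all faces have positive probability, they showed that extraction is possible exactly when some non-zero function has mean zero under every die. The remaining cases were classified in~\cite{BBEG}. The criterion fails as soon as the dice span the probability simplex. So it fails for any model of a physical source that allows a small error in every direction.

This leaves a basic question. What must be added to a deterministic extractor so that it works for every weak source? A second independent source is enough~\cite{CG}, but its independence and entropy have to be taken on trust. Colbeck and Renner~\cite{CR} found an alternative. The extractor may put questions to devices built by the adversary, and may reject if it dislikes the answers. Honest devices share entanglement and are accepted. Dishonest devices may do anything except communicate. The main cost of this approach is the number of devices that must be kept isolated from each other.

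\topic{Extractors for generalized SV sources.}
The protocol of~\cite{CR} handles SV sources of small bias. Gallego et al.~\cite{Gallego} handle every bias, with a number of devices that grows as the error decreases. Later protocols use a fixed number of devices, each under a restriction. Those of~\cite{Brandao,Two} keep the source secret from the adversary. That of Kessler and Arnon-Friedman~\cite{KAF} allows a public source but assumes that the adversary obeys quantum mechanics. That of~\cite{RBH} allows a public source and general no-signaling devices, but then covers a limited range of biases.

We remove these restrictions together. Two devices extract a bit with arbitrarily small error from every generalized SV source that has no deterministic die (Theorem~\ref{thm:sv}). The bit is secret from a no-signaling adversary who knows the entire source. No linear relation among the dice is needed.

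\topic{Extractors for arbitrary weak sources.}
Suppose we know only that an $n$-bit source has min-entropy $k$. Chung, Shi and Wu~\cite{CSW} extract from such sources with error $\epsilon$ using $\mathrm{poly}(n/\epsilon)$ devices. Their extension to no-signaling adversaries~\cite{CSW2} uses exponentially many. Protocols with a fixed number of devices are known for block sources~\cite{Block} and for entropy rates above roughly $0.83$~\cite{PP}. Whether a constant number suffices for general sources is asked in~\cite{KAF}.

We show that for fixed error $O(n/k)$ devices suffice against no-signaling adversaries (Theorem~\ref{thm:ns}). Against quantum adversaries, $O(n/k)$ devices give $\Omega(k)$ bits with error $2^{-\Omega(k)}$ (Theorem~\ref{thm:q}). For any constant entropy rate, these extractors use a constant number of devices and run in polynomial time. As in~\cite{Brandao,KAF}, the devices may be correlated with the source through any classical variable. The results of~\cite{CSW,CSW2} also allow non-classical correlations, which ours do not.

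\topic{How many devices are necessary.}
Our converse (Theorem~\ref{thm:lower}) is an impossibility theorem of Santha-Vazirani type for extractors with $D$ devices. For every such extractor we find deterministic devices, and a source of min-entropy $(n-2)/2^{D-1}$, on which the extractor always accepts and always outputs the same bit. If each device receives at most $T\ge2$ questions, the source can have min-entropy $\Omega(n/(D\log T))$. If the questions depend only on the source, it can have min-entropy $n/(3D+2)-4$.

So no fixed number of devices works for all weak sources. Among extractors whose questions depend only on the source, the right number is $\Theta(n/k)$. Among all polynomial-time extractors, this cannot be improved by more than a factor $O(\log n)$. The closest earlier bound we know is that of Thinh, Sheridan and Scarani~\cite{TSS}. It concerns Bell tests whose settings are read directly off the source.

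\topic{Example.}
Consider the SV source whose coins show heads with probabilities $0.99$ and $0.01$. Its guaranteed entropy rate is about $0.0145$, and two devices extract from it. For general long sources of that rate, every extractor needs at least eight devices. Two devices already fail on general sources of rate $0.49$.

\topic{Proof techniques.}
Call an input bad if the adversary can predict the extractor's output on it. We first build a two-device extractor for which, whatever the devices are, only an exponentially small fraction of inputs is bad. Such an extractor tolerates a linear entropy deficiency. We then apply it to the output of a seedless condenser~\cite{DMOZ}, or to each output of a somewhere condenser~\cite{BKSSW,Zuc}. In the second case we take the parity of the results, as in~\cite{CSW}.

The difficulty is in the first step. The usual way to obtain a secret bit is to hash the answers, but no-signaling adversaries have strong attacks on hashing~\cite{HRW,AT,SW}. We therefore output a single answer and stop at once, following Barrett, Colbeck and Kent~\cite{BCK}. Their protocol uses perfect coins to choose when to stop. A weak source cannot do this, because an adversary can fix the stopping round at a cost of only logarithmically many bits of entropy. Instead we hash the devices' \emph{early answers} to choose the stopping round. The hash value need not be secret. It only has to miss the few rounds in which the devices cheat, and this is a property of their marginal behavior.

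For the converse we form a graph on accepting runs. Two runs are adjacent if the same deterministic devices could produce both. A large clique is a source on which the extractor fails. Non-adjacent runs correspond to orthogonal projectors of the honest devices, and the projectors have large total expectation. We show that this forces a large clique, using the fact that the possible views of each device form a tree.

\topic{Notations.}
Logarithms are in base two. An \emph{$(n,k)$-source} is a random variable on $\B^n$ that takes no value with probability above $2^{-k}$. The indicator of an event $A$ is $\mathbf 1_A$, and $\|\cdot\|$ is the operator norm.

\section{Randomness extraction with untrusted devices}

\begin{definition}[Devices]
A \emph{behavior} of $D$ devices and an adversary is a conditional distribution
\[
W(a_1,\dots,a_D,e\mid q_1,\dots,q_D,z)
\]
over finite sets. Here $q_j$ and $a_j$ are the sequences of $T$ questions and $T$ answers of device $j$, while $z$ is the adversary's choice of measurement and $e$ is its outcome. The behavior is \emph{no-signaling} if
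\begin{itemize}
\item for every $j$ and $0\le t<T$, the sum of $W$ over the last $T-t$ entries of $a_j$ does not depend on the last $T-t$ entries of $q_j$, and
\item the sum of $W$ over $e$ does not depend on $z$.
\end{itemize}
It is \emph{quantum} if it arises from a shared state, with each party measuring only its own system. A device's measurement may depend on its current question and on its own earlier questions and answers.
\end{definition}

Thus devices have unlimited memory. Quantum behaviors are no-signaling.

\begin{definition}[Extractor with devices]
An \emph{extractor with $D$ devices} is a deterministic procedure with input $x\in\B^n$. At each step it selects a device and a question, as a function of $x$ and the answers so far. After asking each device at most $T$ questions, it outputs a bit or rejects. It is \emph{non-adaptive} if the questions put to each device always form a prefix of a sequence that depends only on $x$ and the device.

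For a given behavior, its error on input $x$ is
\[
\err(x)=\max_z\sum_e\Big|\Pr[\text{output }0,\,e\mid x,z]-\Pr[\text{output }1,\,e\mid x,z]\Big|.
\]
It \emph{extracts with error $\epsilon$} from a class of sources if
\begin{itemize}
\item there is a quantum behavior, called \emph{honest}, that is rejected with probability at most $\epsilon$ on every input, and
\item $\E[\err(X)]\le\epsilon$ for every source $X$ in the class and every no-signaling behavior.
\end{itemize}
\end{definition}

The maximum over $z$ is taken for each $x$ separately. So the adversary learns the source before choosing her measurement.

The definition also covers devices that are correlated with the source through a classical variable $\Lambda$ known to the adversary. Suppose that given $\Lambda=\lambda$ the behavior is some $W_\lambda$, independent of $X$, and the distribution of $X$ lies in the class. The error bound then holds for each $\lambda$, and hence on average.

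\subsection{Two devices and exponentially few bad inputs}

\begin{proposition}\label{prop:base}
For $0<\epsilon<1/2$ there are $c=\Theta(\epsilon^2/\log(1/\epsilon))$ and $m_0=O(c^{-1}\log(1/\epsilon))$ with the following property. For every $m\ge m_0$ there is a non-adaptive polynomial-time extractor with two devices and $m$ input bits such that
\begin{itemize}
\item some quantum behavior is rejected with probability at most $2^{-cm}$ on every input, and
\item for every no-signaling behavior, at most $2^{(1-c)m}$ inputs $y$ have $\err(y)>\epsilon$.
\end{itemize}
\end{proposition}

We use the chained Bell test~\cite{BC,BKP}. Let $N$ be even and consider the cycle with vertices $0,\dots,N-1$. A round is specified by an edge of the cycle. Its even endpoint is the question for device 1, and its odd endpoint is the question for device 2. Each device answers with a bit. On the edge $\{N-1,0\}$ the round is \emph{lost} if the answers agree. On any other edge it is lost if they differ.

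Honest devices share a fresh state $(|00\rangle+|11\rangle)/\sqrt2$ in each round. On question $v$ they measure in the standard basis rotated by $\pi v/(2N)$. On every edge they lose with probability $\sin^2(\pi/2N)<3/N^2$.

For an arbitrary no-signaling round, let $I$ be the sum of the losing probabilities of all $N$ edges. Let $p_v$ be the probability of answer $0$ to question $v$. The losing probability of $\{v,v+1\}$ is at least $|p_v-p_{v+1}|$, and that of $\{N-1,0\}$ is at least $|p_{N-1}-(1-p_0)|$. Going once around the cycle gives
\begin{equation}\label{eq:chain}
|2p_v-1|\le I\qquad\text{for every }v.
\end{equation}

\begin{proof}[Proof of Proposition~\ref{prop:base}]
Let $N$ be the least power of two that is at least $\max\{256,50/\epsilon\}$. Put
\[
m_0=4N^2(\log N+1)^2,\qquad c=\frac1{13N^2(\log N+1)}.
\]
Let $t$ be the largest power of two with $2t(\log N+1)\le m$, and put $\theta=8t/N^2$. Then $t>m/(4\log N+4)$, so $t\ge N^2\log N$ and $e^{-\theta/36}\le2^{-cm}$.

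\medskip\noindent\emph{The extractor.}
Read from the input a sequence $w$ of $2t$ edges and a pair $s=(s_1,s_2)\in\mathbb F_{2^t}^2$. Ignore any remaining bits. For $b\in\B^t=\mathbb F_{2^t}$, let $h_s(b)\in\{1,\dots,t\}$ be the index encoded by the first $\log t$ bits of $s_1b+s_2$. For uniform $s$, the values $h_s(b)$ are uniform and pairwise independent.
\begin{enumerate}
\item Play $t$ rounds with edges $w_1,\dots,w_t$. Let $B$ be the string of answers of device 1.
\item Put $J=t+h_s(B)$. Play further rounds with edges $w_{t+1},\dots,w_J$, and stop.
\item Reject if more than $\theta$ of the rounds $1,\dots,J-1$ were lost. Otherwise output the answer of device 1 in round $J$.
\end{enumerate}
For honest devices, the expected number of losses in $2t$ rounds is at most $3\theta/4$. By the Chernoff bound they are rejected with probability at most $e^{-\theta/36}$.

\medskip\noindent\emph{Removing the adversary.}
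Fix a no-signaling behavior. For the analysis we let all $2t$ rounds be played, which does not affect the distribution of the first $J$. The \emph{history} before round $i$ consists of all earlier questions and answers of both devices. Let $I_i$ be the value of $I$ in round $i$ conditioned on this history. Let $A_i$ be the event that at most $\theta$ rounds are lost before round $i$. Both are determined by the history before round $i$.

Fix $(w,s)$, a measurement $z$, and a history before round $J$. If we also condition on $e$, round $J$ is still no-signaling, so \eqref{eq:chain} applies. Since $I$ is linear in the behavior, its average over $e$ is $I_J$. Summing over histories, we get
\begin{equation}\label{eq:err}
\err(w,s)\le\E\big[\mathbf 1_{A_J}\min\{I_J,1\}\,\big|\,w,s\big].
\end{equation}
The right side depends only on the marginal behavior of the two devices.

\medskip\noindent\emph{The devices rarely cheat.}
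Let $w$ be uniform, and let $\ell_i$ indicate that round $i$ is lost. Given the history before round $i$, the mean of $\ell_i$ is $I_i/N$. So the conditional mean of $e^{-\ell_i}$ is $1-(1-e^{-1})I_i/N\le e^{-I_i/2N}$. Put
\[
S=\sum_{i=1}^{2t}\mathbf 1_{A_i}I_i,\qquad F=\sum_{i=1}^{2t}\mathbf 1_{A_i}\ell_i .
\]
Conditioning round by round gives $\E[e^{S/2N-F}]\le1$. Also $F\le\theta+1$ always. Let $G$ be the event $S\le48t/N$, that is, $S/2N\le3\theta$. By Markov's inequality, $\Pr[G^c]\le e^{1-2\theta}\le e^{-\theta}$. Therefore
\begin{equation}\label{eq:w}
\Pr[G^c\mid w]\le1/N\quad\text{for all but a fraction $Ne^{-\theta}$ of the sequences $w$.}
\end{equation}

\medskip\noindent\emph{The early answers have entropy.}
From now on fix $w$; all probabilities are conditioned on it. On the event $G\cap A_{t+1}$ we have $\sum_{i\le t}I_i\le48t/N$. Hence at least $t-96t/N\ge t/2$ of the first $t$ rounds have $I_i\le1/2$. By \eqref{eq:chain}, in such a round each answer of device 1 has conditional probability at most $3/4$. So for every $b\in\B^t$,
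\[
\E\Big[\prod_{i\le t}\mathbf 1_{\{B_i=b_i\}}(4/3)^{\mathbf 1_{\{I_i\le1/2\}}}\Big]\le1,
\]
and consequently
\begin{equation}\label{eq:entropy}
\Pr[B=b,\ G,\ A_{t+1}]\le\mu:=(3/4)^{t/2}.
\end{equation}

\medskip\noindent\emph{The hash finds a good round.}
For $b\in\B^t$ and $1\le j\le t$ define
\[
\beta(b,j)=\E\big[\mathbf 1_{\{B=b\}}\mathbf 1_G\mathbf 1_{A_{t+j}}\min\{I_{t+j},1\}\big].
\]
These numbers do not depend on $s$. Since $A_{t+j}\subseteq A_{t+1}$, inequality \eqref{eq:entropy} gives $\beta(b,j)\le\mu$. The definition of $G$ gives $\frac1t\sum_{b,j}\beta(b,j)\le48/N$. By \eqref{eq:err},
\[
\err(w,s)\le\Pr[G^c\mid w]+\sum_b\beta(b,h_s(b)).
\]
For uniform $s$, the last sum has mean at most $48/N$. Its terms are pairwise independent and lie in $[0,\mu]$, so its variance is at most $\mu$. By Chebyshev's inequality it exceeds $49/N$ for at most a fraction $N^2\mu$ of the pairs $s$.

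Together with \eqref{eq:w}, this shows that $\err(w,s)\le50/N\le\epsilon$ except on a fraction
\[
Ne^{-\theta}+N^2(3/4)^{t/2}\le e^{-\theta/2}\le2^{-cm}
\]
of the inputs. Here each of the two terms is at most $e^{-\theta/2}/2$, because $t\ge N^2\log N$ and $N\ge256$.
\end{proof}

\subsection{Generalized SV sources}

Following~\cite{BEG}, fix a finite set of distributions, called \emph{dice}, on a finite alphabet. A \emph{generalized SV source} is a sequence in which each symbol, conditioned on the earlier ones, is distributed as a mixture of the dice. A die is \emph{deterministic} if it gives probability one to a single symbol.

\begin{theorem}\label{thm:sv}
Suppose that no die is deterministic. Then for every $\epsilon>0$ and all sufficiently large $n$, there is a polynomial-time extractor with two devices that extracts with error $\epsilon$ from all generalized SV sources of length $n$ with these dice.
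\end{theorem}

The hypothesis is necessary. A deterministic die lets the adversary fix the source, and the devices can then replay one accepting run.

\begin{proof}
We use the following theorem of Doron, Moshkovitz, Oh and Zuckerman~\cite{DMOZ}. For all constants $d,\delta,\eta>0$ there are a constant $g$ and a polynomial-time map $\mathrm{Cond}:(\B^d)^n\to\B^m$, with $m=\Omega(n)$, such that the following holds. If each block of $X$ has min-entropy at least $\delta d$ given any values of the earlier blocks, then $\mathrm{Cond}(X)$ is $\eta$-close in total variation distance to an $(m,m-g)$-source.

Encode the alphabet in $\B^d$. No die is deterministic, so our sources satisfy this condition with a common $\delta>0$. Take $\eta=\epsilon/3$, and run the extractor of Proposition~\ref{prop:base} with parameter $\epsilon/3$ on $\mathrm{Cond}(X)$. Its input is one of the at most $2^{(1-c)m}$ bad strings with probability at most $\epsilon/3+2^{g-cm}$. Hence $\E[\err(X)]\le2\epsilon/3+2^{g-cm}$. For large $n$, both this quantity and the honest rejection probability are at most $\epsilon$.
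\end{proof}

\subsection{Arbitrary weak sources}\label{sec:weak}

\begin{theorem}\label{thm:ns}
There is a constant $C$ such that the following holds for $0<\epsilon<1/2$ and $C\epsilon^{-2}\log(1/\epsilon)\log(n/\epsilon)\le k\le n$. There is a non-adaptive extractor with at most
\[
C\,\frac{\log(1/\epsilon)}{\epsilon^2}\cdot\frac nk
\]
devices that extracts with error $\epsilon$ from all $(n,k)$-sources.
\end{theorem}

A general source cannot be condensed by a single map, so we use several. The next lemma is a standard random construction of a somewhere condenser.

\begin{lemma}\label{lem:rows}
Let $0<c<1$, $cm>1$ and $R=\lceil2n/(cm)\rceil$. There are maps $y_1,\dots,y_R:\B^n\to\B^m$ such that, for all sets $\mathcal B_1,\dots,\mathcal B_R\subseteq\B^m$ of size at most $2^{(1-c)m}$, fewer than $2^{m+1}$ strings $x$ have $y_r(x)\in\mathcal B_r$ for every $r$.
\end{lemma}

\begin{proof}
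Choose all values $y_r(x)$ independently and uniformly, and put $K=2^{m+1}$. There are at most $2^{R2^m}$ choices of the sets and at most $2^{nK}$ choices of $K$ distinct strings. Each choice violates the claim with probability at most $2^{-cmRK}$. Since $n\le cmR/2$, the union bound is at most $2^{R2^m(1-cm)}<1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ns}]
Apply Proposition~\ref{prop:base} with parameter $\epsilon/2$ and $m=\lfloor k/2\rfloor$. For large $C$ we have $m\ge m_0$ and $cm\ge\log(4n/\epsilon)$. Take the maps of Lemma~\ref{lem:rows}. For each $r$, run the two-device extractor on $y_r(x)$ with its own pair of devices. Reject if any run rejects, and otherwise output the parity of the $R$ bits. This uses $2R=O(n/(ck))$ devices. Honest devices are rejected with probability at most $R2^{-cm}\le\epsilon$.

Fix a no-signaling behavior and an index $r$. Regard all devices outside pair $r$ as part of the adversary. The enlarged adversary's measurement is a pair $(x',z)$. She runs each other pair $r'$ on $y_{r'}(x')$ and performs $z$. Her outcome consists of $e$ and the results of those runs. This defines a no-signaling behavior for pair $r$, which does not depend on the actual input. Let $\err_r$ be its error function. Once the other results are fixed and none is a rejection, the parity is either the bit of pair $r$ or its complement. The triangle inequality therefore gives
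\[
\err(x)\le\err_r(y_r(x))\qquad\text{for all $x$ and $r$.}
\]
The sets $\mathcal B_r=\{y:\err_r(y)>\epsilon/2\}$ have size at most $2^{(1-c)m}$. By Lemma~\ref{lem:rows}, fewer than $2^{m+1}$ strings $x$ have $\err(x)>\epsilon/2$. For an $(n,k)$-source $X$ we conclude that $\E[\err(X)]\le\epsilon/2+2^{m+1-k}\le\epsilon$.
\end{proof}

If the devices and the adversary are quantum, the number of devices need not depend on the error, and the output can be long. In this setting, consider the subnormalized state of the output and the adversary's system on input $x$ and acceptance. We define $\err(x)$ as its trace distance from the state in which the output is replaced by an independent uniform string.

\begin{theorem}\label{thm:q}
There is a constant $C$ such that for $C\log n\le k\le n$ there is a non-adaptive extractor with $O(n/k)$ devices that extracts $\Omega(k)$ bits from all $(n,k)$-sources, with error $2^{-\Omega(k)}$ against quantum behaviors. Each honest pair need only win every round of the CHSH game independently with probability at least $0.81$, on every pair of questions.
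\end{theorem}

The proof replaces Proposition~\ref{prop:base} by a known entropy bound. It is given in Appendix~\ref{app:q}.

\begin{remark}
For $k=\delta n$ with $\delta$ constant, both extractors can be made to run in polynomial time with a constant number of devices (for fixed $\epsilon$ in Theorem~\ref{thm:ns}). By~\cite{BKSSW,Zuc}, for constants $\delta,c>0$ there are $O(1)$ polynomial-time maps $y_r$ with $m=\Omega(n)$ and the following property. For every $(n,\delta n)$-source $X$, the tuple $(y_r(X))_r$ is $2^{-\Omega(n)}$-close to a mixture of distributions, in each of which some coordinate has min-entropy at least $(1-c/2)m$. Then $\Pr[y_r(X)\in\mathcal B_r\text{ for all }r]\le2^{-\Omega(n)}+2^{-cm/2}$, and this bound replaces Lemma~\ref{lem:rows}.
\end{remark}

\section{Necessary conditions on the number of devices}

The next theorem places no limit on the alphabets, the entanglement or the running time.

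\begin{theorem}\label{thm:lower}
Consider an extractor with $D$ devices and $n$ input bits. Suppose that some quantum behavior is accepted with probability at least $1/2$ on a uniform input. Then there are deterministic non-communicating devices and an $(n,k_0)$-source on which the extractor always accepts and always outputs the same bit, where we may take
\begin{enumerate}
\item[(a)] $k_0=(n-2)/2^{D-1}$ in all cases;
\item[(b)] $k_0=(n-3)/(2D\log(4T+4)+4)$ if each device receives at most $T$ questions;
\item[(c)] $k_0=n/(3D+2)-4$ if the extractor is non-adaptive.
\end{enumerate}
\end{theorem}

On such a source the error is $1$. Combining this with Theorem~\ref{thm:ns} gives the following.

\begin{corollary}
Fix $0<\epsilon<1/2$ and let $k=k(n)\le n$. Extraction with error $\epsilon$ from $(n,k)$-sources is possible for all large $n$ with a bounded number of devices if and only if $k=\Omega(n)$. For $k\ge C_\epsilon\log n$, the least number of devices of a non-adaptive extractor is $\Theta_\epsilon(n/k)$.
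\end{corollary}

We prove parts (a) and (b) here, and part (c) in Appendix~\ref{app:na}.

\subsection{Compatible runs}

A \emph{run} consists of an input $x$ and a possible transcript of the extractor on $x$. The \emph{view} of a device is its alternating sequence of questions and answers. For bookkeeping, we append $x$ to each view as a final dummy question, which needs no answer. We call two runs \emph{compatible} if, for every device, their views differ and the first difference is in a question.

If two distinct runs are not compatible, then on some device their views first differ in an answer. For different inputs this holds because all the views differ. For equal inputs, look at the first place where the transcripts differ. It is an answer, since the extractor is deterministic. In particular, compatible runs have different inputs.

A \emph{clique} is a set of pairwise compatible runs. Within a clique, each answer of a device is a function of the preceding part of its view. So there are deterministic devices that reproduce every run of the clique on its input. Suppose that all these runs accept with the same bit. Then the uniform distribution on their inputs is a source as in Theorem~\ref{thm:lower}, and its min-entropy is the logarithm of the size of the clique. We write $\omega(V)$ for the size of a largest clique in a set $V$ of runs.

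The next lemma is the local orthogonality of quantum correlations~\cite{LO}, for devices used in sequence.

\begin{lemma}\label{lem:proj}
For every quantum behavior there are a unit vector $\psi$ and projectors $E_v$, one for each run $v$, with the following properties. The probability of $v$ given its input is $\langle\psi,E_v\psi\rangle$. If $u$ and $v$ are distinct and not compatible, then $E_uE_v=0$.
\end{lemma}

\begin{proof}
Purify the shared state. We may assume that in round $i$ a device applies a unitary $U_i$, depending on its first $i$ questions, and that its answer is the content of a fresh register. Later unitaries use this register only as a control. To a view with $i$ answers, assign the projector $U^\dagger\Pi U$. Here $U=U_i\cdots U_1$, and $\Pi$ projects the answer registers onto the given answers.

Extending a view can only shrink its projector. Two views that differ only in their last answer have orthogonal projectors. Hence so do any two views that first differ in an answer. Let $E_v$ be the tensor product of the projectors of the $D$ views in $v$.
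\end{proof}

By the hypothesis of Theorem~\ref{thm:lower}, there is a bit such that the set $V_0$ of runs accepting with that bit satisfies
\begin{equation}\label{eq:mass}
\sum_{v\in V_0}\langle\psi,E_v\psi\rangle\ge2^{n-2}.
\end{equation}
It remains to bound $\omega(V_0)$ from below.

\subsection{Arbitrary extractors}

The argument extends the usual proof of the Erd\H os-Szekeres theorem on monotone subsequences to several partial orders, in the spirit of~\cite{LMPT}.

\begin{proof}[Proof of Theorem~\ref{thm:lower}(a)]
Fix a linear order on all questions, including the dummy ones. Let $\sigma\in\{+,-\}^D$ have $\sigma_1=+$. Write $u<_\sigma v$ if $u$ and $v$ are compatible and, at the first difference on each device $j$, the question of $u$ is the smaller one when $\sigma_j=+$ and the larger one when $\sigma_j=-$.

This relation is transitive. Indeed, suppose $u<_\sigma v<_\sigma w$. On each device, $u$ and $w$ first differ at the earlier of the two first differences. That position is a question, and it is ordered as $\sigma$ requires. So $<_\sigma$ is a partial order whose chains are cliques. Any two compatible runs are comparable in one of these $2^{D-1}$ orders.

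For each $\sigma$, label $v\in V_0$ with the length of the longest $<_\sigma$-chain in $V_0$ ending at $v$. There are at most $\omega(V_0)^{2^{D-1}}$ label vectors. Runs with the same vector are not compatible, so their projectors are orthogonal. Together they contribute at most $1$ to \eqref{eq:mass}. Hence $\omega(V_0)^{2^{D-1}}\ge2^{n-2}$.
\end{proof}

\subsection{Extractors with a bounded number of questions}

For a set $V$ of runs, put $M_V=\sum_{v\in V}E_v$. Let $K=(4T+4)^D$.

\begin{lemma}\label{lem:split}
If $\|M_V\|\ge2$, there are $U,U'\subseteq V$ such that every run in $U$ is compatible with every run in $U'$, and
\[
\min\{\|M_U\|,\|M_{U'}\|\}\ge\|M_V\|/(16K^2).
\]
\end{lemma}

\begin{proof}
Write $M=M_V$ and $\lambda=\|M\|$. By Lemma~\ref{lem:proj}, $M^2-M$ is the sum of $E_uE_v$ over ordered compatible pairs in $V$.

A \emph{prefix} is a sequence of between $0$ and $T$ question-answer pairs. Color each triple (device, prefix, next question) red or blue, independently and uniformly. For a tuple $g=(g_1,\dots,g_D)$ of prefixes, let $U_g$ be the set of runs in $V$ whose view on each device $j$ begins with $g_j$ and continues with a red question. Define $U'_g$ in the same way with blue.

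Every pair in $U_g\times U'_g$ is compatible, and $g$ is its tuple of longest common prefixes. Conversely, a compatible pair with longest common prefixes $g$ lies in $U_g\times U'_g$ with probability $4^{-D}$. Therefore
\begin{equation}\label{eq:square}
M^2-M=4^D\,\E\Big[\sum_gM_{U_g}M_{U'_g}\Big].
\end{equation}

Let $\rho\lambda$ be the largest value of $\min\{\|M_{U_g}\|,\|M_{U'_g}\|\}$ over all colorings and all $g$. Fix a coloring, and fix one of the $(T+1)^D$ choices for the lengths of $g_1,\dots,g_D$. The sets $U_g$ with these lengths are disjoint, and so are the sets $U'_g$. Thus $\sum_gM_{U_g}\le M$ and $\sum_gM_{U'_g}\le M$. Summing over those $g$ with $\|M_{U_g}\|\le\rho\lambda$, the Cauchy-Schwarz inequality gives
\[
\Big\|\sum_gM_{U_g}M_{U'_g}\Big\|\le\Big\|\sum_gM_{U_g}^2\Big\|^{1/2}\Big\|\sum_gM_{U'_g}^2\Big\|^{1/2}\le(\rho\lambda^2)^{1/2}(\lambda^2)^{1/2}=\sqrt\rho\,\lambda^2 .
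\]
The remaining $g$ have $\|M_{U'_g}\|\le\rho\lambda$, and their sum obeys the same bound. Now \eqref{eq:square} and $\lambda\ge2$ give $\lambda^2/2\le\lambda^2-\lambda\le2K\sqrt\rho\,\lambda^2$. Hence $\rho\ge1/(16K^2)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}(b)]
Let $\gamma=\log(16K^2)=2D\log(4T+4)+4$. We show by induction on $|V|$ that $\omega(V)\ge(\|M_V\|/2)^{1/\gamma}$ for every nonempty $V$. If $\|M_V\|<2$, a single run is a large enough clique. Otherwise the sets $U,U'$ of Lemma~\ref{lem:split} are disjoint and nonempty, and
\[
\omega(V)\ge\omega(U)+\omega(U')\ge2\big(2^{-\gamma}\|M_V\|/2\big)^{1/\gamma}=(\|M_V\|/2)^{1/\gamma}.
\]
By \eqref{eq:mass}, $\|M_{V_0}\|\ge2^{n-2}$. Hence $\log\omega(V_0)\ge(n-3)/\gamma$.
\end{proof}

\section{Future Work}

We have not determined the exact order of the number of devices for adaptive extractors. With $T$ questions per device, our bounds differ by a factor $O(\log T)$. With no limit on $T$, the answer lies between about $\log(n/k)$ and $O(n/k)$. Theorem~\ref{thm:lower}(a) also shows that two devices cannot handle entropy rates below $1/2$. We do not know whether they can handle every rate above it.

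Our extractors for general sources assume that the devices' prior information about the source is classical. It remains open whether $O(n/k)$ devices suffice when that information is quantum, as in~\cite{CSW}.

Against no-signaling adversaries, we extract one bit, and the honest devices must have noise $O(\epsilon^2)$. The number of devices in Theorem~\ref{thm:ns} also depends on $\epsilon$. We do not know whether this last dependence is necessary.

\appendix

\section{Proof of Theorem~\ref{thm:q}}\label{app:q}

In the CHSH game, two devices receive bits $q_1,q_2$ and win if the parity of their answers is $q_1q_2$. We use the entropy accumulation bound of Arnon-Friedman, Renner and Vidick~\cite{ARV}, in the case where every round is a test round. It gives absolute constants $\eta,\kappa>0$ with the following property. Let two quantum devices play $t$ rounds in sequence with independent uniform questions. Let $A$ denote all answers, $Q$ all questions, and $E$ the adversary's system. Let $\Omega$ be the event that at least $0.8t$ rounds are won. Then for every $0<\zeta<1/2$, either $\Pr[\Omega]\le\zeta$, or the state conditioned on $\Omega$ has smooth min-entropy
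\[
H_{\min}^{\zeta}(A\mid QE)\ge\eta t-\kappa\sqrt{t\log(1/\zeta)}.
\]

Take $t=\lfloor k/8\rfloor$ and $\zeta=2^{-\alpha t}$, where $\alpha=\min\{\eta/8,\eta^2/(4\kappa^2)\}$. The right side is then at least $\eta t/2$.

Consider the following two-device extractor with $m=4t$ input bits. It uses $2t$ bits as questions and rejects unless $\Omega$ occurs. It then multiplies $A$ by the other $2t$ bits in $\mathbb F_{2^{2t}}$ and outputs the first $\lfloor\eta t/4\rfloor$ bits. This hash family is two-universal. By the quantum leftover hash lemma~\cite{TSSR}, the average error over inputs is at most $2\zeta+2^{-\eta t/8}\le3\zeta$. This also holds if $\Pr[\Omega]\le\zeta$. By Markov's inequality, the error exceeds $3\sqrt\zeta$ on at most a fraction $\sqrt\zeta=2^{-cm}$ of the inputs, where $c=\alpha/8$.

Run this extractor on the $R=O(n/k)$ strings $y_r(x)$ of Lemma~\ref{lem:rows}, with separate pairs of devices. Reject if any run rejects, and otherwise output the bitwise parity of the results. For each $r$, let $\err_r$ be the error of pair $r$ when the systems of all other devices are included in $E$. Running those devices is a quantum operation on this enlarged system. Adding their outputs to an independent uniform string leaves it independent and uniform. Hence $\err(x)\le\err_r(y_r(x))$. As in Section~\ref{sec:weak},
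\[
\E[\err(X)]\le3\sqrt\zeta+2^{m+1-k}=2^{-\Omega(k)}.
\]
By Hoeffding's inequality, honest devices are rejected with probability at most $Re^{-2t/10^4}$. This is $2^{-\Omega(k)}$ when $k\ge C\log n$ and $C$ is large. Honest devices exist because $\cos^2(\pi/8)>0.81$. \qed

\section{Proof of Theorem~\ref{thm:lower}(c)}\label{app:na}

Let $q_j(x)$ be the sequence of $T$ questions prepared for device $j$ on input $x$, followed by the dummy question $x$. A \emph{context} is a $D$-tuple of sequences, each consisting of $T$ questions and a dummy question. Put $q(x)=(q_1(x),\dots,q_D(x))$, and write $q(S)=\{q(x):x\in S\}$.

Call a family of contexts \emph{classical} if some distribution over deterministic devices reproduces the honest distribution of answers in each context of the family. We need two facts. The second is a form of the gluing argument of Vorob'ev~\cite{Vor}.
\begin{itemize}
\item Any two contexts form a classical family. On each device, take the longest common prefix of the two sequences. By no-signaling, the answers along these prefixes have the same joint distribution in both contexts. Sample them first, and then complete the two contexts independently.
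\item Let two classical families both contain a context $s$. Suppose that on each device $j$, every common prefix of a sequence from the first family and a sequence from the second is a prefix of $s_j$. Then their union is classical. Sample the answers in $s$, and then sample the two families independently given these answers.
\end{itemize}

\begin{lemma}\label{lem:classical}
Let $\alpha=1/\log(3\cdot6^D)$. For every nonempty $S_0\subseteq\B^n$ and every context $s$, there is $S\subseteq S_0$ with $|S|\ge|S_0|^\alpha$ such that $\{s\}\cup q(S)$ is classical.
\end{lemma}

\begin{proof}
We use induction on $|S_0|$. The first fact covers $|S_0|=1$. Otherwise split $S_0$ into disjoint sets $U,U'$, each of size at least $|S_0|/3$. For $j=1,\dots,D$ in turn, we choose a sequence $s'_j$ and shrink $U$ and $U'$ by a factor of at most $6$.

Relative to a sequence $\pi$, the \emph{branch} of $x$ is the shortest prefix of $q_j(x)$ that is not a prefix of $\pi$. If $q_j(x)=\pi$, which happens for at most one $x$, that $x$ forms a branch of its own. Call a branch \emph{crowded} if it contains more than half of $U$ and more than half of $U'$.

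If no branch relative to $s_j$ is crowded, put $s'_j=s_j$. Otherwise restrict $U$ and $U'$ to the crowded branch, losing a factor of at most $2$. Then build $s'_j$ one question at a time, always taking the most common continuation among the remaining elements of $U$. Relative to $s'_j$, every branch contains at most half of $U$, except possibly the one-element branch. That branch contains no element of $U'$. In either case, no branch relative to $s'_j$ is crowded. Moreover,
\begin{equation}\label{eq:old}
\text{for $x\in U\cup U'$, every common prefix of $q_j(x)$ and $s_j$ is a prefix of $s'_j$.}
\end{equation}

Next we separate $U$ from $U'$. If some branch relative to $s'_j$ contains more than half of $U$, restrict $U$ to that branch and $U'$ to the other branches. Otherwise the branches can be divided into two groups, each containing at least a third of $U$. Restrict $U'$ to a group that contains at least half of it, and $U$ to the other group. This loses a factor of at most $3$, and now
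\begin{equation}\label{eq:sep}
\text{for $x\in U$, $x'\in U'$, every common prefix of $q_j(x)$ and $q_j(x')$ is a prefix of $s'_j$.}
\end{equation}

Later restrictions preserve \eqref{eq:old} and \eqref{eq:sep}. At the end, $U$ and $U'$ each have size at least $|S_0|/(3\cdot6^D)=2^{-1/\alpha}|S_0|$. Apply the induction hypothesis to each of them with the context $s'$. We obtain $S_1\subseteq U$ and $S_2\subseteq U'$, each of size at least $|S_0|^\alpha/2$. By \eqref{eq:sep} and the second fact, $\{s'\}\cup q(S_1\cup S_2)$ is classical. By \eqref{eq:old}, we can glue this family to $\{s,s'\}$ along $s'$. So $S=S_1\cup S_2$ works.
\end{proof}

To finish, let $S_0$ be the set of inputs on which the honest devices are accepted with probability at least $1/4$. Then $|S_0|\ge2^n/3$. We have $1/(3D+2)\le\alpha\le1/4$. So Lemma~\ref{lem:classical} gives $S\subseteq S_0$ of size at least $2^{n/(3D+2)-1}$ such that $q(S)$ is classical. By averaging, some deterministic devices are accepted on at least $|S|/4$ inputs of $S$. At least $|S|/8$ of these inputs give the same output bit. The uniform distribution on them is the required source. \qed

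\end{document}
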